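\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\re}{\operatorname{Re}}

\title{Null controllability of hypoelliptic heat equations\\ in dimension two: an area criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a real-analytic sum of squares of vector fields on a closed surface, satisfying H\"ormander's condition. Away from its degenerate set, $L$ defines a Riemannian metric. We prove that the area of this metric, rather than the number of Lie brackets, governs the null controllability of $\partial_t+L$. If the uncontrolled region has a neighborhood of finite area, the equation is null controllable in any positive time. If the area is infinite near one interior point of that region, small-time null controllability fails, and if it diverges there at a power rate, null controllability fails in every time. Both controllability in any time and its failure in all times occur for every number of brackets larger than one. The positive result also holds for smooth coefficients. It combines a local resolvent estimate, a count of eigenvalues and a Carleman estimate in isothermal coordinates. The negative results rely on a complex deformation of the surface.
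\end{abstract}

\section{Introduction}

\subsection{Main result}

Let $M$ be a compact connected surface without boundary and $\mu$ a smooth positive density on $M$. Let $X_1,\dots,X_m$ be smooth real vector fields which satisfy H\"ormander's condition: with their iterated Lie brackets, they span the tangent plane at every point. We set $L=\sum_j X_j^*X_j$, with adjoints in $L^2(M,\mu)$, and study the control system
\begin{equation}\label{eq}
\partial_t f+Lf=v\,1_\omega\quad\text{in }(0,T)\times M,\qquad f(0)=f_0,
\end{equation}
where $\omega\subset M$ is a nonempty open set. We call the structure \emph{analytic} when $M$, $\mu$ and the $X_j$ are real analytic.

\begin{Def}[Null controllability]
System \eqref{eq} is \emph{null controllable in time $T$} when each $f_0\in L^2(M)$ can be driven to $f(T)=0$ by some $v\in L^2((0,T)\times M)$. The infimum of such times is denoted by $T^*(\omega)\in[0,+\infty]$.
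\end{Def}

The degeneracy of $L$ is measured by the smooth function
$$\D:=\sum_{i<j}\mu(X_i,X_j)^2 .$$
Outside $\Sigma:=\{\D=0\}$ the operator is elliptic, and its principal symbol defines a Riemannian metric $\g$. The area of a set $U$ for this metric is
$$\Area(U)=\int_U \D^{-1/2}\,d\mu\in[0,+\infty].$$

\begin{Def}
A point $p\in M$ is
\begin{itemize}
\item \emph{subcritical} if it has a neighborhood of finite area;
\item \emph{supercritical} if, for some $\sigma<1/2$, the function $\D^{-\sigma}$ is integrable on no neighborhood of $p$;
\item \emph{critical} otherwise.
\end{itemize}
\end{Def}

We prove the following classification.

\begin{thm}\label{main}
Assume that the structure is analytic.
\begin{enumerate}
\item If all the points of $M\setminus\omega$ are subcritical, then $T^*(\omega)=0$.
\item If $M\setminus\overline\omega$ contains a point which is not subcritical, then $T^*(\omega)>0$.
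\item If $M\setminus\overline\omega$ contains a supercritical point, then $T^*(\omega)=+\infty$.
\end{enumerate}
\end{thm}

\begin{Cor}\label{cor:area}
For an analytic structure, system \eqref{eq} is null controllable in every positive time from every nonempty open set if and only if $\Area(M)<+\infty$.
\end{Cor}

Nothing is assumed on the shape of $\Sigma$, which may have isolated points, crossings, cusps and tangencies. The type of a point is easy to find.

\begin{Prop}\label{jets}
Let $p\in\Sigma$ and let $z$ denote local coordinates centered at $p$.
\begin{enumerate}
\item If $\D^{-\sigma}$ is integrable near $p$ for some $\sigma>1/2$, then $\D\ge c|z|^{2k}$ near $p$ for some $c,k>0$.
\item In the analytic case, $p$ is subcritical if and only if it is isolated in $\Sigma$ and the Hessian of $\D$ at $p$ is not zero. Then $\D^{-\sigma}$ is integrable near $p$ for some $\sigma>1/2$.
\item In the analytic case, $p$ is supercritical if and only if $\D=l(z)^4+O(|z|^5)$ for some linear form $l$, possibly zero.
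\end{enumerate}
\end{Prop}

\begin{Cor}\label{cor:brackets}
Let $\gamma,n\in\mathbb N^*$. On $M=(\R/2\pi\mathbb Z)^2$ with $\mu=dx\,dy$, take
$$X_1=\partial_x,\qquad X_2=(\sin x)^\gamma\,\partial_y,\qquad X_3=(\sin y)^n\,\partial_y .$$
Then $\Sigma$ has four points, and exactly $\gamma$ iterated brackets are needed at each of them. Assume that $\Sigma\not\subset\overline\omega$. Then
$$T^*(\omega)=0\ \text{ if }\ \tfrac1\gamma+\tfrac1n>1,\qquad
T^*(\omega)>0\ \text{ if }\ \tfrac1\gamma+\tfrac1n=1,\qquad
T^*(\omega)=+\infty\ \text{ if }\ \tfrac1\gamma+\tfrac1n<1 .$$
\end{Cor}

Thus, for every $\gamma\ge2$, there are two operators with the same degenerate set and the same number $\gamma$ of brackets, one null controllable in any time and the other in no time.

By duality, null controllability in time $T$ amounts to the following property.

\begin{Def}[Observability]
The semigroup $e^{-tL}$ is \emph{observable in $\omega$ in time $T$} when there is a constant $C_T$ such that
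\begin{equation}\label{obs}
\|e^{-TL}g_0\|_{L^2(M)}^2\le C_T\int_0^T\|e^{-tL}g_0\|_{L^2(\omega)}^2\,dt\qquad\forall g_0\in L^2(M).
\end{equation}
\end{Def}

Let $E_\lambda$ be the span of the eigenfunctions of $L$ with eigenvalue at most $\lambda$. Theorem~\ref{main} is a consequence of the next statement, in which the structure is only smooth unless otherwise specified.

\begin{thm}\label{OI}
\begin{enumerate}
\item Assume that $\D^{-\sigma}$ is integrable on a neighborhood of $M\setminus\omega$ for some $\sigma>1/2$. Then there are $\alpha\in(0,1)$ and $C>0$ such that
\begin{equation}\label{spec}
\|u\|_{L^2(M)}\le Ce^{C\lambda^\alpha}\|u\|_{L^2(\omega)}\qquad\forall\lambda\ge0,\ u\in E_\lambda ,
\end{equation}
and \eqref{obs} holds for all $T>0$, with $C_T\le C\exp(CT^{-\alpha/(1-\alpha)})$ for $T\le1$.
\item Assume that the structure is analytic near a point $p\notin\overline\omega$ which is not subcritical. Then \eqref{obs} fails for all small $T>0$.
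\item If this point $p$ is supercritical, then \eqref{obs} fails for all $T>0$.
\end{enumerate}
\end{thm}

\subsection{Motivation and bibliographical comments}

\subsubsection{Grushin-type equations}

Beauchard, Cannarsa and Guglielmi \cite{BCG} studied $\partial_t-\partial_x^2-|x|^{2\gamma}\partial_y^2$ on a rectangle, controlled from a vertical strip away from $\{x=0\}$. They found $T^*=0$ for $\gamma<1$, $0<T^*<\infty$ for $\gamma=1$ and $T^*=\infty$ for $\gamma>1$. For this operator $\D=|x|^{2\gamma}$, so their three regimes are exactly the subcritical, critical and supercritical ones. Fractional values of $\gamma$ are not covered by Theorem~\ref{main}, but they obey the same criterion. Similarly, the threshold $\alpha<2$ of \cite{CMV} for $\partial_x(x^\alpha\partial_x)$ on $(0,1)$ says that the interval has finite length.

For $\gamma=1$, the value of $T^*$ was computed in several geometries \cite{BMM,BDE,DK,DKR}. Koenig \cite{Ko17} proved that $T^*=\infty$ when $\omega$ avoids a horizontal strip. Hence, at a critical point, local information cannot decide whether $T^*$ is finite.

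\subsubsection{Null controllability and Lie brackets}

In \cite[Section 1.2.5]{BCG} the authors asked for a general result linking null controllability to the number of brackets in H\"ormander's condition. The expected picture has been that one bracket forces a positive minimal time and that more brackets prevent null controllability; see the discussion in \cite{BHT}.

The closest results concern almost-Riemannian surfaces, where $\Sigma$ contains a smooth curve along which the number of brackets is constant. Vanlaere \cite{Va} confirmed the expected obstructions when the variables separate near this curve. Boulard, Hayat and Tr\'elat \cite{BHT} removed this assumption for structures which are analytic near a whole singular circle $Z$. With one bracket, they show that $T^*>0$ if $Z\not\subset\overline\omega$, and they compute $T^*$ for thin collars. With more brackets, they show that $T^*=\infty$ if $\omega$ is at positive distance from all of $Z$; this also holds under a Gevrey assumption.

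Statements 2 and 3 of Theorem~\ref{OI} apply to arbitrary analytic singularities, and they only require a neighborhood of one point to be unobserved. Statement 1 shows that the expected picture is wrong in general, even when the most degenerate points are far from $\omega$. Together they answer the question of \cite{BCG} for analytic sums of squares in dimension two.

\subsubsection{Spectral inequalities}

In the elliptic case, \eqref{spec} holds with $\alpha=1/2$ \cite{LR,LRL}. For analytic operators of step $k$, Laurent and L\'eautaud \cite{LL} proved the tunneling bound $e^{C\lambda^{k/2}}$ for eigenfunctions, and estimates of the cost of approximate controllability. As soon as $k\ge2$, an exponent $k/2$ is too large to give null controllability in small time. We know of no earlier inequality with $\alpha<1$ for a H\"ormander operator with an unobserved isolated degenerate point. The simplest example is $\partial_x^2+\partial_y(x^2+y^2)\partial_y$, whose principal part is that of M\'etivier's operator \cite{Me}.

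\subsection{Structure of the article}

Section~\ref{sec:proof} contains the proofs. Subsections~\ref{ss:known} and~\ref{ss:normal} collect known estimates, give a normal form and prove Proposition~\ref{jets}. The strategy is explained in Subsection~\ref{ss:strategy}. Subsection~\ref{ss:resolvent} provides two local estimates, from which the positive statement is derived in Subsection~\ref{ss:pos}. The negative statements are proved in Subsection~\ref{ss:neg}, and Theorem~\ref{main} is deduced in Subsection~\ref{ss:end}. Section~\ref{sec:ccl} lists what remains open.

\section{Proof of Theorem \ref{OI}}\label{sec:proof}

\subsection{Well posedness and known estimates}\label{ss:known}

Functions are complex valued. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(M,\mu)$, and $\|\cdot\|_K$ for the norm of $L^2(K,\mu)$. Let $q(u,v)=\sum_j\langle X_ju,X_jv\rangle$ and $q(u)=q(u,u)$. Let $V$ be the completion of $C^\infty(M)$ for $q(u)+\|u\|^2$. Then $L$ is the nonnegative self-adjoint operator associated with $(q,V)$, and \eqref{eq} is solved by Duhamel's formula. We use five published results.

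\smallskip
\noindent\textbf{(K1)} \cite{Ho,RS} The operator $L$ is hypoelliptic, and $\|u\|_{H^\varepsilon}^2\le C(q(u)+\|u\|^2)$ for some $\varepsilon>0$. So $L$ has compact resolvent and smooth eigenfunctions.

\smallskip
\noindent\textbf{(K2)} \cite{RS} If smooth fields $Y_1,\dots,Y_r$ satisfy H\"ormander's condition on $\R^2$, then $\|Y_iY_jv\|_{L^2}\le C(\|\sum_kY_k^2v\|_{L^2}+\|v\|_{L^2})$ for smooth $v$ supported in a fixed compact set.

\smallskip
\noindent\textbf{(K3)} For $0<t\le1$, the heat kernel of $L$ satisfies $p_t(z,z)\le C/\mu(B(z,\sqrt t))$, where $B$ is the sub-Riemannian ball \cite{JSC}. The volume formula of \cite[Theorem 1]{NSW} gives $\mu(B(z,r))\ge cr^2\D(z)^{1/2}$ for $r\le1$. Hence
$$p_t(z,z)\le Ct^{-1}\D(z)^{-1/2}.$$

\noindent\textbf{(K4)} \cite{LR,LRL} Let $\mathcal W\subset M\setminus\Sigma$ be a connected open set which meets $\omega$, and let $K\subset\mathcal W$ be compact. Chaining the local elliptic interpolation inequalities gives a compact set $K'\subset\mathcal W$ and constants $C>0$, $\theta\in(0,1)$ with the following property. Every smooth solution of $\partial_s^2F=LF$ on $[0,3]\times M$ with $F(0)=0$ satisfies
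$$\|F\|_{H^1((1,2);L^2(K))}\le C\|F\|_{H^1((0,3)\times K')}^{1-\theta}\|\partial_sF(0)\|_\omega^\theta .$$

\noindent\textbf{(K5)} \cite{LR,Mi} Inequality \eqref{spec} with $\alpha<1$ implies \eqref{obs} for all $T>0$, with the bound on $C_T$ given in Theorem~\ref{OI}.

\subsection{Normal form and degenerate points}\label{ss:normal}

\begin{Lem}\label{normal}
Near any $p\in M$ there are coordinates $z=(x,y)$ centered at $p$, analytic if the structure is, in which
$$\sum_j|X_ju|^2=|u_x|^2+a|u_y|^2,\qquad d\mu=\rho\,dx\,dy,\qquad \rho(0)=1,\qquad \D=\rho^2a .$$
Moreover $a=\sum_jb_j^2$ for smooth functions $b_j$, and the fields $\partial_x$, $b_j\partial_y$ satisfy H\"ormander's condition. The function $\sqrt a$ is Lipschitz, and $a(x,0)\asymp x^{2\gamma}$ near $0$ for some integer $\gamma\ge0$.
\end{Lem}

\noindent\textbf{Proof:} The tensor $A=\sum_jX_j\otimes X_j$ does not vanish at $p$. The method of characteristics gives a function $x$ with $x(p)=0$ and $A(dx,dx)=1$. The field $A(dx,\cdot)$ is transverse to the level sets of $x$. Let $y$ be a first integral of this field with $y(p)=0$ and $dy(p)\neq0$, scaled so that $\rho(0)=1$. Then $A(dx,dy)=0$. Writing $X_j=c_j\partial_x+b_j\partial_y$, we get $A=\operatorname{diag}(1,a)$ with $a=\sum b_j^2$, and $\D=\rho^2a$ by the Cauchy--Binet formula.

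The $X_j$ belong to the module generated by $\partial_x$ and the $b_j\partial_y$, so these fields satisfy H\"ormander's condition. If all the $b_j(\cdot,0)$ were flat at $0$, so would be the $\partial_y$-component of every bracket restricted to $\{y=0\}$. This is excluded. $\Box$

\medskip
\noindent\textbf{Proof of Proposition \ref{jets}:} If the Hessian of $\D$ vanishes at $p$, then $\D=O(|z|^4)$ because $\D\ge0$, and $\D^{-1/2}$ is not integrable near $p$. Otherwise, the Morse lemma with a parameter gives coordinates $(z_1,z_2)$, analytic if $\D$ is, in which $\D=z_1^2+h(z_2)$ with $h\ge0$ and $h(0)=0$.

If $h$ vanishes to a finite order $2k$, then $\D\asymp z_1^2+z_2^{2k}$, and $\D^{-\sigma}$ is integrable exactly when $\sigma<\frac12+\frac1{2k}$. If $h$ is flat, then $\D\le C_k(z_1^2+z_2^{2k})$ for every $k$, so no exponent $\sigma>1/2$ is admissible. In the analytic case a flat $h$ is zero, $p$ is not isolated in $\Sigma$, and $\D^{-1/2}=|z_1|^{-1}$ is not integrable. This proves statements 1 and 2.

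If $\D=z_1^4+O(|z|^5)$ or $\D=O(|z|^5)$, then $\D\le C|z_2|^5$ where $|z_1|\le|z_2|^{5/4}$. So $\D^{-9/20}$ is not integrable, and $p$ is supercritical.

For the converse, let $\sigma<1/2$. If $|F''|\ge c$ on a bounded interval, then $\{|F|\le t\}$ has measure $O(\sqrt t)$, so $\int|F|^{-\sigma}$ is bounded in terms of $c$, $\sigma$ and the length of the interval. If the Hessian of $\D$ is not zero, we apply this on parallel lines and find that $\D^{-\sigma}$ is integrable. Otherwise $\D=r^4F(r,\vartheta)$ in polar coordinates, where $F(0,\cdot)$ comes from a nonnegative quartic form. Unless this form is $l^4$, the zeros of $F(0,\cdot)$ have order exactly two. Then $\int F^{-\sigma}d\vartheta$ is bounded for small $r$, and $\D^{-\sigma}$ is integrable because $r^{1-4\sigma}$ is. $\Box$

\subsection{Strategy for the proof of Theorem \ref{OI}}\label{ss:strategy}

For $\lambda\ge2$ and $u\in E_\lambda$ we introduce the $\ell^2$-valued smooth function
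$$\uu:=\big((2\lambda)^{-n}L^nu\big)_{n\ge0}.$$
Its first component is $u$, and $L\uu$ is $2\lambda$ times the shift of $\uu$. Hence
\begin{equation}\label{vec}
|L\uu|\le2\lambda|\uu|\ \text{ pointwise},\qquad\|\uu\|\le2\|u\|,\qquad q(\uu)\le4\lambda\|u\|^2 .
\end{equation}

Under the assumption of statement 1, there are only finitely many degenerate points outside $\omega$. Around each of them we remove a disc $U$ of radius $\lambda^{-\delta}$ and proceed as follows.
\begin{itemize}
\item A Carleman estimate in isothermal coordinates propagates smallness up to $\partial U$. The H\"older exponent deteriorates only like $1/\log\lambda$.
\item Inside $U$ there are $O(\lambda\Area(U))$ Dirichlet modes of energy $O(\lambda)$. We remove them one at a time, and each removal costs a power of $\lambda$ thanks to a resolvent estimate.
\end{itemize}
The total cost is subexponential because $\Area(U)$ is a negative power of $\lambda$. The removal of modes by a polynomial in $L$ is in the spirit of the moment method \cite{FR}. Resolvent estimates have been used for parabolic control in \cite{DM,LS}, and positive commutators along the degenerate direction for the Grushin operator in \cite{BS}.

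For the negative statements we use Gaussian packets in $y$, as Koenig did for the fractional heat equation \cite{Ko20}. Their evolution is estimated by a local complex deformation, a method taken from the theory of resonances \cite{Hu}. The deformation has to follow the complex zeros of $a$, and for this we use Whitney's interpolation formula \cite{Wh,PP}.

\subsection{A local resolvent estimate and a count of modes}\label{ss:resolvent}

The next estimate holds at every point, whatever its type. It reflects the fact that $y$ is monotone along the bicharacteristics of $\xi^2+a\eta^2$.

\begin{Prop}\label{res}
Every $p\in M$ has a neighborhood $B$ such that, for some $C,\kappa>0$,
$$\|u\|\le C(1+\nu)^\kappa\|(L-\nu)u\|\qquad\forall\nu\ge0,\ u\in C_c^\infty(B).$$
\end{Prop}

\noindent\textbf{Proof:} In the coordinates of Lemma~\ref{normal}, multiplication by $\sqrt\rho$ conjugates $L$ to $P=P_0+W$, where $P_0=-\partial_x^2-\partial_ya\partial_y$ and $W$ is smooth and real. Let $0\le\chi\le1$ be a cutoff equal to $1$ near the origin. We replace $W$ and $b_j$ by $\chi W$ and $\chi b_j$, and we add $b_0=1-\chi$ to the list. Then $P$ is defined on $\R^2$ and unchanged near the origin, $a=\sum b_j^2$ equals $1$ outside a compact set, and H\"ormander's condition holds everywhere. In this proof, norms are those of $L^2(\R^2)$.

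We have $(\partial_xb_j)\partial_y=[\partial_x,b_j\partial_y]$, and $\partial_xb_j$ has compact support. Apply (K2) to a cutoff of $v$, and bound the first order terms by means of $\|v_x\|^2+\|\sqrt a\,v_y\|^2=\langle P_0v,v\rangle$. This gives
\begin{equation}\label{max}
\sum_j\|(\partial_xb_j)v_y\|\le C(\|P_0v\|+\|v\|)\qquad\forall v\in\mathcal S(\R^2).
\end{equation}
Let $0<\ell\le1$, $u\in C_c^\infty((-\ell,\ell)^2)$ and $\nu\ge0$. Set
$$f=(P-\nu)u,\qquad\Lambda=(1+D_y^2)^{1/2},\qquad v=\Lambda^{-1/2}u,\qquad\mathcal E=\|\sqrt a\,v_y\|,$$
where $D_y=-i\partial_y$. The function $v$ is in $\mathcal S(\R^2)$ and vanishes for $|x|\ge\ell$. Constants do not depend on $\ell$ or $\nu$. We use the Weyl calculus in $y$, with $x$ as a parameter and the usual symbol classes $S^k$.

\smallskip
\emph{First step: We prove that}
\begin{equation}\label{st1}
\mathcal E^2\le C\|v\|^2+C\|f\|\,\|u\|.
\end{equation}
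Choose a real $\upsilon\in C_c^\infty(\R)$ with $\upsilon(y)=y$ on $[-1,1]$. Let $G$ be the bounded self-adjoint operator with symbol $\upsilon(y)\eta/\langle\eta\rangle$. Then $|\langle[P,G]u,u\rangle|\le C\|f\|\|u\|$.

The operator $G$ commutes with $\partial_x^2$, and $D_yaD_y+W$ has symbol $a\eta^2$ modulo $S^0$. Since $\partial_\eta(\eta/\langle\eta\rangle)=\langle\eta\rangle^{-3}$, the symbol of $i[P,G]$ is $2\upsilon'a\eta^2/\langle\eta\rangle$ modulo $S^{-1}$. We may replace $\upsilon'$ by $1$ in the quadratic form, because $u$ is supported in $|y|<1$. Finally, $\Lambda^{-1/2}D_yaD_y\Lambda^{-1/2}$ has symbol $a\eta^2/\langle\eta\rangle$ modulo $S^{-1}$. Therefore $\langle i[P,G]u,u\rangle=2\mathcal E^2+O(\|v\|^2)$, which gives \eqref{st1}.

\smallskip
\emph{Second step: We prove that $F:=(P_0-\nu)v$ satisfies}
\begin{equation}\label{st2}
\|F\|\le\|f\|+C(\mathcal E+\|v\|).
\end{equation}
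We have
$$F=\Lambda^{-1/2}f-\Lambda^{-1/2}W\Lambda^{1/2}v+[D_yaD_y,\Lambda^{-1/2}]\Lambda^{1/2}v .$$
The operator in the second term has order $0$. The one in the third term is $\frac1{2i}a_yD_y$ modulo an operator of order $0$. Since $|a_y|\le C\sqrt a$, we obtain \eqref{st2}.

\smallskip
\emph{Third step: We prove that, for $\ell$ small enough,}
\begin{equation}\label{st3}
\|v\|^2\le\|f\|\,\|u\|.
\end{equation}
Assume the contrary. Then $v\neq0$ and $\|f\|\le\|v\|$, because $\|v\|\le\|u\|$. By \eqref{st1} and \eqref{st2}, $\mathcal E+\|F\|\le C\|v\|$. Poincar\'e's inequality gives $\|v\|\le\ell\|v_x\|$. From $\nu\|v\|^2=\|v_x\|^2+\mathcal E^2-\langle F,v\rangle$ we then get $(1+\nu)\|v\|^2\le C\|v_x\|^2$.

Integration by parts yields
$$2\|v_x\|^2=\re\langle F,2xv_x+v\rangle+\int xa_x|v_y|^2 .$$
The first term on the right is at most $C\ell\|v_x\|^2$. Since $a_x=2\sum b_j\partial_xb_j$, inequality \eqref{max} bounds the second one by
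$$C\ell\,\mathcal E\,\big(\|F\|+(1+\nu)\|v\|\big)\le C\ell(1+\nu)\|v\|^2\le C\ell\|v_x\|^2 .$$
For small $\ell$ this forces $v=0$, a contradiction.

\smallskip
\emph{Conclusion.} We may assume that $\|f\|\le\|u\|$. Then (K1) gives $\|\Lambda^\varepsilon u\|^2\le C(1+\nu)\|u\|^2$. Interpolating between $\Lambda^{-1/2}$ and $\Lambda^\varepsilon$, we find $\|u\|^2\le C(1+\nu)^{1/(2\varepsilon)}\|v\|^2$. We conclude with \eqref{st3}. $\Box$

\medskip
The area enters through the following estimate.

\begin{Prop}\label{count}
Let $B$ be as in Proposition~\ref{res}. There is $C>0$ such that, for every open set $U\subset B$ of finite area, every real $\chi\in C_c^\infty(U)$, every $\lambda\ge2$ and every $u\in E_\lambda$,
$$\|\chi u\|\le\lambda^{C\lambda\Area(U)}\,\|[L,\chi]\uu\| .$$
\end{Prop}

\noindent\textbf{Proof:} Let $L_U$ be the self-adjoint operator on $L^2(U)$ defined by the closure of $q$ on $C_c^\infty(U)$. Let $\nu_1,\dots,\nu_N$ be its eigenvalues in $[0,4\lambda]$, with multiplicity, and let $\psi_1,\dots,\psi_N$ be orthonormal eigenfunctions, extended by zero. With $t=1/(4\lambda)$, Jensen's inequality gives $\langle e^{-tL}\psi_i,\psi_i\rangle\ge e^{-t\nu_i}\ge e^{-1}$. Summing over $i$ and using (K3),
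\begin{equation}\label{weyl}
N\le e\int_Up_t(z,z)\,d\mu\le C\lambda\Area(U).
\end{equation}
For $w\in E_\lambda$, put $J(w)=\|[L,\chi]\mathbf w\|$. This seminorm satisfies
$$\|[L,\chi]w\|\le J(w),\qquad J((L-\nu_i)w)\le6\lambda J(w).$$

Let $\Pi$ be the spectral projector of $L_U$ on $(4\lambda,\infty)$. From $L_U(\chi\mathbf w)=\chi L\mathbf w+[L,\chi]\mathbf w$ and the shift structure of $L\mathbf w$, we get
$$4\lambda\|\Pi\chi\mathbf w\|\le\|\Pi L_U\chi\mathbf w\|\le2\lambda\|\Pi\chi\mathbf w\|+J(w).$$
In particular
\begin{equation}\label{high}
\|\Pi\chi w\|\le J(w)\qquad\forall w\in E_\lambda .
\end{equation}

Now let $u_0=u$ and $u_j=(L-\nu_j)u_{j-1}$ for $1\le j\le N$, so that $J(u_j)\le(6\lambda)^jJ(u)$. For each $i$ we have $u_N=(L-\nu_i)w_i$ with $w_i=\prod_{j\neq i}(L-\nu_j)u$. Therefore
$$|\langle\chi u_N,\psi_i\rangle|=|\langle[L,\chi]w_i,\psi_i\rangle|\le(6\lambda)^{N-1}J(u).$$
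Together with \eqref{high}, this gives $\|\chi u_N\|\le(N+1)(6\lambda)^NJ(u)$.

Finally, we apply Proposition~\ref{res} to $\chi u_{j-1}$. With $H=C(1+4\lambda)^\kappa\ge1$, it gives
$$\|\chi u_{j-1}\|\le H\big(\|\chi u_j\|+J(u_{j-1})\big).$$
By iteration, $\|\chi u\|\le(2N+1)(6\lambda H)^NJ(u)\le\lambda^{CN}J(u)$. The result follows from \eqref{weyl}. $\Box$

\subsection{Proof of the positive statement of Theorem \ref{OI}}\label{ss:pos}

We begin with isothermal coordinates at an isolated degenerate point.

\begin{Lem}\label{iso}
Let $p\in\Sigma$ and assume that $\D\ge c|z|^{2k}$ near $p$. There is a homeomorphism $\zeta$ from an arbitrarily small neighborhood of $p$ onto $\{|\zeta|<3\}\subset\mathbb C$, with $\zeta(p)=0$, such that:
\begin{itemize}
\item $\zeta$ and $\zeta^{-1}$ are H\"older continuous;
\item away from $p$, $\zeta$ is a smooth diffeomorphism and $\g=\varrho^2|d\zeta|^2$;
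\item $\varrho$, $\varrho^{-1}$ and $\D^{-1}$ are bounded by $C|\zeta|^{-C}$.
\end{itemize}
\end{Lem}

\noindent\textbf{Proof:} We work on a small square $Q$ in the coordinates of Lemma~\ref{normal}, where $\g=dx^2+a^{-1}dy^2$. Set
$$\Psi(x,y)=(X(x,y),y),\qquad X(x,y)=\int_0^x\sqrt{a(s,y)}\,ds .$$
The map $\Psi$ is Lipschitz, and locally bi-Lipschitz away from the origin. Since $\sqrt a\ge c|x|^k$, we have $|X(x,y)-X(x',y)|\ge c|x-x'|^{k+1}$. So $\Psi$ is injective and $\Psi^{-1}$ is H\"older continuous. As $X_y$ is bounded,
$$dX^2+dy^2=(\sqrt a\,dx+X_y\,dy)^2+dy^2\asymp a\,dx^2+dy^2=a\,\g\quad\text{a.e.}$$
Hence $\Psi$ carries $\g$ to a measurable conformal structure of bounded dilatation, which we extend by the standard structure outside $\Psi(Q)$.

The measurable Riemann mapping theorem \cite{Ah} gives a quasiconformal map $F$ of $\mathbb C$, with $F(0)=0$, which turns this structure into the standard one. Both $F$ and $F^{-1}$ are locally H\"older continuous \cite{Ah}. Then $\zeta=F\circ\Psi$ is conformal for $\g$ on $Q\setminus\{0\}$, hence a smooth diffeomorphism there. We multiply $\zeta$ by a constant so that its range contains $\{|\zeta|\le3\}$, and we restrict it.

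It remains to estimate $\varrho$ at a point $z_0\neq0$. Put $\alpha_0=a(z_0)$. Then $\alpha_0\ge c|z_0|^{2k}\ge c|\zeta(z_0)|^C$, which gives the bound on $\D^{-1}$. Consider the map
$$\mathcal T(x',y')=z_0+c_1\alpha_0\,(x',\sqrt{\alpha_0}\,y')$$
on the unit disc. For a small fixed $c_1$, the function $a\circ\mathcal T/\alpha_0$ takes values in $[1/2,2]$, and its derivatives are bounded uniformly in $z_0$. So the metrics $(c_1\alpha_0)^{-2}\mathcal T^*\g$ are uniformly elliptic and uniformly smooth. They have isothermal coordinates $w$, mapping a neighborhood of $0$ onto the unit disc, with $w(0)=0$ and with $w$, $w^{-1}$ uniformly bounded in $C^1$.

The function $\Xi=\zeta\circ\mathcal T\circ w^{-1}$ is holomorphic, injective and bounded on the unit disc, and $\varrho(z_0)\asymp\alpha_0/|\Xi'(0)|$. Cauchy's estimate gives $|\Xi'(0)|\le C$. Koebe's growth theorem and the H\"older continuity of $\zeta^{-1}$ give
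$$2|\Xi'(0)|\ge|\Xi(1/2)-\Xi(0)|\ge c\alpha_0^C .$$
The bounds on $\varrho$ follow. $\Box$

\begin{Prop}\label{point}
Let $p\in\Sigma$ and assume that $\D^{-\sigma}$ is integrable near $p$ for some $\sigma>1/2$. There are an open neighborhood $B_p$ of $p$, a compact set $K_p\subset M\setminus\Sigma$ and $\beta_p\in[3/4,1)$ with the following property. For every $\beta\in(\beta_p,1)$, every large $\lambda$ and every $u\in E_\lambda$,
$$\|u\|_{B_p}\le e^{C\tau\log\lambda}\|\uu\|_{K_p}+e^{-\tau/2}\|u\|,\qquad\text{where }\tau=\lambda^\beta .$$
\end{Prop}

\noindent\textbf{Proof:} By Proposition~\ref{jets}, Lemma~\ref{iso} applies. We take the domain of $\zeta$ inside the set $B$ of Proposition~\ref{res}, and so small that $\D^{-\sigma}$ is integrable on it. Put
$$B_p=\{|\zeta|<e^{-1}\},\qquad K_p=\{e^{-2}\le|\zeta|\le e\}.$$
In this proof we write $\zeta=e^{t+i\vartheta}$. The symbols $\nabla$ and $\Delta$ refer to the flat cylinder with coordinates $(t,\vartheta)$, and $\|\cdot\|_*$ is its $L^2$ norm. For an interval $I$, we denote by $\mathcal N(I)$ the $H^1$ norm of $\uu$ on $\{t\in I\}$.

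Since $d\mu$ is $\D^{1/2}$ times the Riemannian measure,
$$L\uu=-\Delta_\g\uu-\tfrac12\langle\nabla_\g\log\D,\nabla_\g\uu\rangle_\g .$$
By \eqref{vec} and Lemma~\ref{iso}, there is $\kappa>0$ such that
\begin{equation}\label{ineq}
|\Delta\uu|\le Ce^{\kappa|t|}(\lambda|\uu|+|\nabla\uu|)\qquad\text{for }t\le0 .
\end{equation}
Fix $0<\delta<1/(8\kappa)$ and let $S=\delta\log\lambda$. On $\{-S-3\le t\le0\}$, the measures $d\mu$ and $dt\,d\vartheta$ are comparable up to factors $\lambda^C$, and so are the metrics $\g$ and $dt^2+d\vartheta^2$. Therefore \eqref{vec} gives
\begin{equation}\label{ends}
\mathcal N([-S-3,-S-2])\le\lambda^C\|u\|,\qquad\mathcal N([-1,0])\le\lambda^C\|\uu\|_{K_p},
\end{equation}
where the second bound is Caccioppoli's inequality.

Let $U=\{|\zeta|<e^{-S}\}$. By H\"older's inequality and the H\"older continuity of $\zeta^{-1}$, there is $c_2>0$ such that
\begin{equation}\label{area}
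\Area(U)\le C\mu(U)^{1-\frac1{2\sigma}}\le C\lambda^{-c_2}.
\end{equation}
We set $\beta_p=\max(3/4,1-c_2)$.

\smallskip
\emph{First step: A Carleman estimate.} On $[-S-3,0]$, define
$$\phi(t)=2\tau t+\frac{\tau t^2}{2(S+3)},\qquad\text{so that}\quad\tau\le\phi'\le2\tau,\quad\phi''=\frac\tau{S+3}.$$
We claim that every smooth $\ell^2$-valued $v$ with compact support in $\{-S-3<t<0\}$ satisfies
\begin{equation}\label{carl}
\tau\|e^\phi v\|_*\le\|e^\phi\nabla v\|_*\le\Big(\frac{S+3}\tau\Big)^{1/2}\|e^\phi\Delta v\|_* .
\end{equation}
The first inequality follows from $\re\int e^{2\phi}v_t\cdot\bar v=-\int\phi'e^{2\phi}|v|^2$.

For the second one we use the classical identity for the Cauchy--Riemann operators $Z_\pm=\partial_t\pm i\partial_\vartheta$. With $w=e^\phi v$,
$$\|e^\phi Z_\pm v\|_*^2=\|w_t\|_*^2+\|(\pm i\partial_\vartheta-\phi')w\|_*^2+\int\phi''|w|^2\ge\phi''\|e^\phi v\|_*^2 .$$
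Apply this to $Z_\mp v$ in place of $v$, and average over the two signs. Since $Z_+Z_-=\Delta$ and $|Z_+v|^2+|Z_-v|^2=2|\nabla v|^2$, we obtain \eqref{carl}.

\smallskip
\emph{Second step: Propagation up to $U$.} Take $v=\psi(t)\uu$, where $\psi=1$ on $[-S-2,-1]$, $\psi$ has compact support in $(-S-3,0)$, and $\psi'$, $\psi''$ are bounded independently of $\lambda$. By \eqref{ineq} and the first inequality of \eqref{carl},
$$\|e^\phi\Delta v\|_*\le C\lambda^{\kappa\delta}\Big(\frac\lambda\tau\|e^\phi\nabla v\|_*+\mathcal N([-1,0])+e^{\phi(-S-2)}\mathcal N([-S-3,-S-2])\Big).$$
We have $\lambda^{1+\kappa\delta}\tau^{-3/2}(S+3)^{1/2}\to0$, because $\beta>3/4$ and $\kappa\delta<1/8$. So the first term is absorbed in \eqref{carl} for large $\lambda$.

On $[-S-1,-1]$ we have $\phi\ge-2\tau(S+1)$ and $\phi\ge\phi(-S-2)+\tau$. With \eqref{ends}, this gives
\begin{equation}\label{prop}
\mathcal N([-S-1,-1])\le\lambda^C\big(e^{2\tau(S+1)}\|\uu\|_{K_p}+e^{-\tau}\|u\|\big).
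\end{equation}

\emph{Third step: The inside of $U$.} Let $\chi=\chi_0(t+S)$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,-1]$ and vanishes on $[-1/2,\infty)$. Then $\chi\in C_c^\infty(U)$ and $\|[L,\chi]\uu\|\le\lambda^C\mathcal N([-S-1,-1])$. Proposition~\ref{count} and \eqref{area} yield
$$\|u\|_{B_p}\le\|\chi u\|+\lambda^C\mathcal N([-S-1,-1])\le\lambda^{C+C\lambda^{1-c_2}}\mathcal N([-S-1,-1]).$$
Since $\beta>1-c_2$, the last prefactor is $e^{o(\tau)}$. We conclude with \eqref{prop}. $\Box$

\medskip
The set $K_p$ lies in the elliptic region, where the classical theory applies.

\begin{Lem}\label{ell}
Assume that every connected component of $M\setminus\Sigma$ meets $\omega$, and let $K\subset M\setminus\Sigma$ be compact. There are $C,\theta>0$ such that, for $\lambda\ge2$, $u\in E_\lambda$ with $\|u\|=1$, and every integer $n_0\ge\sqrt\lambda$,
$$\|\uu\|_K\le e^{Cn_0\log n_0}\|u\|_\omega^\theta+2^{-n_0}.$$
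\end{Lem}

\noindent\textbf{Proof:} The function $F(s)=L^{-1/2}\sinh(sL^{1/2})u$ is entire in $s$, and $\|F(s)\|\le|s|e^{|s|\sqrt\lambda}$. Its $H^1$ norm on $(0,3)\times K'$ is at most $e^{C\sqrt\lambda}$ for each compact set $K'\subset M\setminus\Sigma$. We apply (K4) in the finitely many components which meet $K$, and get
$$\|F(s)\|_K\le e^{C\sqrt\lambda}\|u\|_\omega^\theta\qquad\text{for }s\in[1,2].$$
The function $\log\|F(s)\|_K$ is subharmonic. By the two-constants theorem in $\{|s|<3\}\setminus[1,2]$, the same bound holds for $|s|\le1/2$, with other values of $C$ and $\theta$. Since $L^nu=F^{(2n+1)}(0)$, Cauchy's estimates give
$$\|L^nu\|_K\le2^{2n+1}(2n+1)!\,e^{C\sqrt\lambda}\|u\|_\omega^\theta .$$
We use this for $n\le n_0$, and the bound $\|L^nu\|\le\lambda^n$ for $n>n_0$. $\Box$

\medskip
\noindent\textbf{Proof of statement 1 of Theorem \ref{OI}:} By Proposition~\ref{jets}, each point of the compact set $\Sigma\setminus\omega$ is isolated in $\Sigma$. So this set is finite; call it $\mathcal P$.

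Suppose that a component of $M\setminus\Sigma$ does not meet $\omega$. Its boundary lies in $\mathcal P$, so it is open and closed in the connected set $M\setminus\mathcal P$. It then equals $M\setminus\mathcal P$, which meets $\omega$. This contradiction shows that Lemma~\ref{ell} applies.

Let $K$ be the union of the sets $K_p$, $p\in\mathcal P$, and of $M\setminus(\omega\cup\bigcup_{p\in\mathcal P}B_p)$. It is a compact subset of $M\setminus\Sigma$. Choose $\beta\in(3/4,1)$ larger than all the $\beta_p$, and set $\tau=\lambda^\beta$. Let $\lambda$ be large and let $u\in E_\lambda$ with $\|u\|=1$. Proposition~\ref{point} and Lemma~\ref{ell} give
$$1\le\|u\|_\omega+e^{C\tau\log\lambda}\big(e^{Cn_0\log n_0}\|u\|_\omega^\theta+2^{-n_0}\big)+Ce^{-\tau/2}.$$
Take $n_0=\lceil\tau(\log\lambda)^2\rceil$. The terms which do not contain $\|u\|_\omega$ tend to $0$, so
$$\|u\|_\omega\ge\exp\big(-C\lambda^\beta(\log\lambda)^3\big).$$
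This proves \eqref{spec} for any $\alpha\in(\beta,1)$ and large $\lambda$. It then holds for all $\lambda$, because $E_\lambda$ increases with $\lambda$. Observability follows from (K5). $\Box$

\subsection{Proof of the negative statements of Theorem \ref{OI}}\label{ss:neg}

The counterexamples live in coordinate rectangles where the structure is almost independent of $y$, also for complex $y$. Below, $\varepsilon_0$ is a small absolute constant, fixed in the proof of Proposition~\ref{deform}.

\begin{Def}[Analytic box]
An \emph{analytic box} is an open set $\mathcal R\subset M$ with smooth coordinates $(s,y)\in(-R,R)\times(y_0-h,y_0+h)$, together with a continuous function $a_0(s)\ge0$, such that the following holds. Write $d\mu=\mathsf m\,ds\,dy$ and $\mathsf m\sum_j|X_ju|^2=\mathsf A\nabla u\cdot\nabla\bar u$, with $\mathsf A$ symmetric.
\begin{enumerate}
\item The coefficients $\mathsf m$ and $\mathsf A$ extend continuously to $(-R,R)\times\{y\in\mathbb C:|y-y_0|<h\}$, holomorphically in $y$.
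\item On this set,
$$|\mathsf m-1|\le\varepsilon_0,\quad|\mathsf A_{11}-1|\le\varepsilon_0,\quad|\mathsf A_{12}|\le\varepsilon_0\sqrt{a_0},\quad|\mathsf A_{22}-a_0|\le\varepsilon_0a_0 .$$
\item For $R/2\le|s|<R$, we have $a_0(s)\ge(h/R)^2$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{deform}
There are absolute constants $c,C>0$ with the following property. Let $\mathcal R$ be an analytic box, and let $I\subset(-R/2,R/2)$ be an interval of length $\delta$ on which $\sqrt{a_0}\le b$. Put $\mathfrak a=h\delta/b$ and assume that $\mathfrak a\ge\delta^2$. Then there is $g_0\neq0$ such that, for all $t>0$,
$$\|e^{-tL}g_0\|\ge e^{-Ct/\delta^2}\|g_0\|,\qquad\|e^{-tL}g_0\|_{M\setminus\mathcal R}\le Ce^{-c\mathfrak a/\delta^2}\|g_0\| .$$
\end{Prop}

Up to a constant factor, $\mathfrak a$ is a lower bound for the area of $I\times(y_0-h,y_0+h)$.

\medskip
\noindent\textbf{Proof:} Fix $\chi_0,\chi_1\in C_c^\infty((-1,1);[0,1])$ such that $\chi_0=1$ on $[-1/2,1/2]$, $\chi_0$ is supported in $[-3/4,3/4]$, and $\chi_1=1$ on $[-3/4,3/4]$. Write $Y=(y-y_0)/h$.

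\smallskip
\emph{First step: The initial state.} Let $\eta=1/(b\delta)$, so that $h\eta=\mathfrak a/\delta^2\ge1$. Choose a nonzero $\psi\in C_c^\infty(I)$ with $\|\psi'\|_{L^2}\le C\delta^{-1}\|\psi\|_{L^2}$, and set
$$g_0(s,y)=\psi(s)\chi_1(Y)E(y),\qquad E(y)=\exp\big(h\eta\,(iY-Y^2)\big).$$
Then $\|g_0\|^2\asymp h(h\eta)^{-1/2}\|\psi\|_{L^2}^2$, and
$$q(g_0)\le C(\delta^{-2}+b^2\eta^2)\|g_0\|^2=2C\delta^{-2}\|g_0\|^2 .$$
Jensen's inequality for the spectral measure of $g_0$ gives the lower bound on $\|e^{-tL}g_0\|$.

\smallskip
\emph{Second step: The deformed forms.} Let $\varphi=h\chi_0(s/R)\chi_0(Y)$. Then $|\varphi_y|\le C$, and $|\varphi_s|\le C\sqrt{a_0}$ by the third condition on the box. For small real $\theta$, the map $\Phi_\theta(s,y)=(s,y+\theta\varphi)$, extended by the identity, is a diffeomorphism of $M$. A change of variables gives, for smooth $u$ and $v$,
$$q(u,v)=q_\theta(u\circ\Phi_\theta,v\circ\Phi_\theta),\qquad\langle u,v\rangle=\langle u\circ\Phi_\theta,v\circ\Phi_\theta\rangle_\theta .$$
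The forms $q_\theta$ and $\langle\cdot,\cdot\rangle_\theta$ are unchanged outside $\mathcal R$. In $\mathcal R$ their integrands are
$$(1+\theta\varphi_y)\,(\mathsf A\circ\Phi_\theta)J_\theta\nabla u\cdot J_\theta\nabla\bar v\qquad\text{and}\qquad(1+\theta\varphi_y)\,(\mathsf m\circ\Phi_\theta)\,u\bar v,$$
where
$$J_\theta\xi=\Big(\xi_1-\frac{\theta\varphi_s\,\xi_2}{1+\theta\varphi_y},\ \frac{\xi_2}{1+\theta\varphi_y}\Big).$$
These formulas make sense for small complex $\theta$, and they are holomorphic in $\theta$.

For the norm $|\xi|_0^2=|\xi_1|^2+a_0|\xi_2|^2$ we have $|J_\theta\xi-\xi|_0\le C|\theta||\xi|_0$. Hence we can fix absolute constants $\varepsilon_0$ and $\theta_0\le1/2$ such that, for $|\theta|<2\theta_0$,
$$|q_\theta(u,v)-q(u,v)|\le\tfrac1{10}q(u)^{1/2}q(v)^{1/2},\qquad|\langle u,v\rangle_\theta-\langle u,v\rangle|\le\tfrac1{10}\|u\|\|v\| .$$
In particular $q_\theta$ extends to $V$. For real $\theta$, composition with $\Phi_\theta$ is an isomorphism of $V$.

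\smallskip
\emph{Third step: The resolvent outside $\mathcal R$.} Put $g_\theta=\psi(s)\chi_1(Y)E(y+\theta\varphi)$. This function is holomorphic in $\theta$, and equals $g_0\circ\Phi_\theta$ for real $\theta$. Let $z\neq0$ with $|\arg z|\le3\pi/4$. We have $|q(u)+z\|u\|^2|\ge\frac13(q(u)+|z|\|u\|^2)$, and therefore
$$|q_\theta(u,u)+z\langle u,u\rangle_\theta|\ge\tfrac15\big(q(u)+|z|\|u\|^2\big).$$
By the Lax--Milgram theorem there is a unique $w_\theta\in V$ such that
$$q_\theta(w_\theta,v)+z\langle w_\theta,v\rangle_\theta=\langle g_\theta,v\rangle_\theta\qquad\forall v\in V .$$
It is holomorphic in $\theta$, and $|z|\|w_\theta\|\le6\|g_\theta\|$.

For real $\theta$, uniqueness gives $w_\theta=((L+z)^{-1}g_0)\circ\Phi_\theta$. So the restriction of $w_\theta$ to $M\setminus\mathcal R$ does not depend on real $\theta$. By analytic continuation, it does not depend on complex $\theta$ either. Taking $\theta=i\theta_0$, we obtain
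$$\|(L+z)^{-1}g_0\|_{M\setminus\mathcal R}\le6|z|^{-1}\|g_{i\theta_0}\| .$$
Now $e^{-tL}=\frac1{2\pi i}\int e^{zt}(L+z)^{-1}dz$. The contour consists of the rays $\{|\arg z|=3\pi/4,\ |z|\ge1/t\}$ and of the arc of $\{|z|=1/t\}$ which joins them through $1/t$. Hence
$$\|e^{-tL}g_0\|_{M\setminus\mathcal R}\le C\|g_{i\theta_0}\|\qquad\forall t>0 .$$

For $s\in I$ we have $\varphi=h\chi_0(Y)$, so that
$$\log|E(y+i\theta_0\varphi)|=-h\eta\big(\theta_0\chi_0(Y)+Y^2-\theta_0^2\chi_0(Y)^2\big)\le-\theta_0h\eta/2 .$$
Thus $\|g_{i\theta_0}\|\le C(h\eta)^{1/4}e^{-\theta_0h\eta/2}\|g_0\|$, which completes the proof. $\Box$

\medskip
We now show that analytic boxes exist at all small scales near any analytic degenerate point.

\begin{Lem}\label{box}
Assume that the structure is analytic near $p\in\Sigma$, and use the notation of Lemma~\ref{normal}. There is $\varepsilon>0$ such that, for every small $y_0>0$, there is an analytic box with
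$$h=\varepsilon y_0,\qquad R=y_0^{1/(\gamma+1)},\qquad a_0(s)=a(s,y_0).$$
This box shrinks to $p$ as $y_0\to0$. The zeros of $a(\cdot,y_0)$ near $0$ are $O(y_0^{1/\gamma})$.
\end{Lem}

\noindent\textbf{Proof:} Here $\gamma\ge1$. By the theorems of Weierstrass and Puiseux, near the origin and for $\re y>0$,
$$a(x,y)=e(x,y)\prod_{j=1}^n(x-\xi_j(y))^{k_j},\qquad\sum_jk_j=2\gamma .$$
The function $e$ is analytic with $e(0)>0$, and the $\xi_j$ are distinct convergent series in a fractional power of $y$. For real $y$, complex conjugation permutes the $\xi_j(y)$.

Since $\sqrt a$ is Lipschitz, $a(x,y_0)\le Cy_0^2$ for real $|x|\le y_0^{1/\gamma}$. A monic polynomial of given degree which is bounded on $[-1,1]$ has bounded roots. After rescaling, this gives
$$|\xi_j(y_0)|\le Cy_0^{1/\gamma}=o(R).$$
Consequently $a_0\le CR^{2\gamma}$ on $(-R,R)$, and $a_0\asymp R^{2\gamma}=(y_0/R)^2$ for $R/2\le|s|<R$. So the third condition on a box holds when $\varepsilon$ is small.

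Every convergent Puiseux series $F$ satisfies $|F'(y)|\le C|F(y_0)|/y_0$ for $|y-y_0|\le y_0/2$ and small $y_0$. Put $d_j(y)=\xi_j(y)-\xi_j(y_0)$ and $r_j(s)=|s-\xi_j(y_0)|$. Taking $F=\xi_j$ and $F=\xi_i-\xi_j$, we get, for complex $|y-y_0|<\varepsilon y_0$ and real $s$,
\begin{equation}\label{roots}
|d_j'|\le Cy_0^{1/\gamma-1},\qquad|d_i-d_j|\le C\varepsilon(r_i+r_j).
\end{equation}
Following Whitney, we define
$$\Theta(s,y)=s+\sum_j\pi_j(s)d_j(y),\qquad\pi_j=\frac{r_j^{-2}}{\sum_ir_i^{-2}} .$$
The numbers $\xi_j(y_0)$ are distinct, so the $\pi_j$ are rational functions without real poles. The function $\Theta$ is holomorphic in $y$, and real for real $y$.

Let $r=r_{j_0}$ be the smallest of the $r_j$. We have $\sum_i\pi_i=1$, $\pi_ir_i\le r$ and $|\pi_i'|\le4\pi_i/r$. Hence \eqref{roots} gives
\begin{gather*}
\Theta-\xi_j(y)-(s-\xi_j(y_0))=\sum_i\pi_i(d_i-d_j)=O(\varepsilon r_j),\\
\Theta_s-1=\sum_i\pi_i'(d_i-d_{j_0})=O(\varepsilon),\\
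\sqrt{a_0}\,|\Theta_y|\le CR^\gamma y_0^{1/\gamma-1}=Cy_0^{1/(\gamma(\gamma+1))}\qquad(|s|<R).
\end{gather*}
The first line shows that $a(\Theta,y)=a_0(s)\,(1+O(\varepsilon)+o(1))$, where $o(1)$ refers to $y_0\to0$. The second line shows that $(s,y)\mapsto(\Theta(s,y),y)$ is a diffeomorphism for real $y$. In the coordinates $(s,y)$,
$$\mathsf m=\rho\Theta_s,\qquad\mathsf A_{11}=\frac{\rho\,(1+a\Theta_y^2)}{\Theta_s},\qquad\mathsf A_{12}=-\rho a\Theta_y,\qquad\mathsf A_{22}=\rho a\Theta_s,$$
where $\rho$ and $a$ are evaluated at $(\Theta,y)$. These coefficients are holomorphic in $y$. They satisfy the second condition on a box if we choose first $\varepsilon$ and then $y_0$ small enough. $\Box$

\medskip
\noindent\textbf{Proof of statements 2 and 3 of Theorem \ref{OI}:} For small $y_0$, the boxes of Lemma~\ref{box} do not meet $\omega$. If \eqref{obs} holds in time $T$, then Proposition~\ref{deform} gives
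$$e^{-2CT/\delta^2}\le C^2\,T\,C_T\,e^{-2c\mathfrak a/\delta^2}$$
for every admissible interval $I$ in such a box. Therefore, for any family of intervals with $\delta\to0$ and $\liminf\mathfrak a>0$,
\begin{equation}\label{Tmin}
T\ge\frac cC\,\limsup\mathfrak a .
\end{equation}

Assume that $p$ is not subcritical. By Proposition~\ref{jets}, one of the following two cases occurs.

\smallskip
\emph{First case: $p$ is not isolated in $\Sigma$.} Since $a(x,0)\asymp x^{2\gamma}$, there are zeros $(x_0,y_0)$ of $a$ with $y_0\ne0$ arbitrarily close to the origin. Changing $y$ into $-y$ if necessary, we fix one with $y_0>0$ small. Then $|x_0|<R/4$. Let $I$ be centered at $x_0$, with length $\delta\to0$. As $\sqrt a$ is Lipschitz, we can take $b=C\delta$, and $\mathfrak a=h/C$ is a positive constant.

\smallskip
\emph{Second case: $a=O(|z|^4)$.} Let $y_0\to0$ and $I=(0,y_0)$. This interval lies in $(-R/2,R/2)$ because $R\ge y_0^{1/2}$. We can take $b=Cy_0^2$, and $\mathfrak a=\varepsilon/C$ is again a positive constant.

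\smallskip
In both cases \eqref{Tmin} gives a positive lower bound on $T$. This is statement 2.

Assume now that $p$ is supercritical, so that $a=(c_1x+c_2y)^4+O(|z|^5)$. We let $y_0\to0$.
\begin{itemize}
\item If $c_1\neq0$, let $I$ have center $-c_2y_0/c_1$ and length $y_0^{5/4}$. We can take $b=Cy_0^{5/2}$, and then $\mathfrak a\asymp y_0^{-1/4}$.
\item If $c_1=0$, let $I=(0,y_0^{4/5})$. We can take $b=Cy_0^2$, and then $\mathfrak a\asymp y_0^{-1/5}$.
\end{itemize}
These intervals lie in $(-R/2,R/2)$, and $\mathfrak a\to\infty$. So no finite $T$ satisfies \eqref{Tmin}. This is statement 3. $\Box$

\medskip
The argument of this subsection is local. It applies without change to the Dirichlet problem on any open set containing $p$.

\subsection{End of the proof of Theorem \ref{main}}\label{ss:end}

Suppose that all the points of $M\setminus\omega$ are subcritical. By Proposition~\ref{jets} and compactness, $\D^{-\sigma}$ is integrable on a neighborhood of $M\setminus\omega$ for some $\sigma>1/2$. So the three statements of Theorem~\ref{main} follow by duality from those of Theorem~\ref{OI}.

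If $\Area(M)$ is finite, all points are subcritical. If it is infinite, compactness gives a point which is not subcritical, and we take for $\omega$ a small disc away from it. This proves Corollary~\ref{cor:area}.

In Corollary~\ref{cor:brackets} we have $\D=(\sin x)^{2\gamma}+(\sin y)^{2n}$. By Proposition~\ref{jets}, the four zeros of $\D$ are subcritical if $\min(\gamma,n)=1$, critical if $\gamma=n=2$, and supercritical otherwise. At each of them, $\gamma$ brackets of $X_2$ with $X_1$ produce a nonzero multiple of $\partial_y$. Fewer brackets cannot, as one sees by giving weight $1$ to $x$ and weight $\gamma+1$ to $y$. $\Box$

\section{Conclusion and open problems}\label{sec:ccl}

For an analytic sum of squares on a closed surface, the effect of an uncontrolled degenerate point is as follows:
\begin{itemize}
\item if the area is finite near the point, it is no obstacle to control in small time;
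\item if the area is infinite, it prevents control in small time;
\item if the point is supercritical, it prevents control in any time.
\end{itemize}
Theorem~\ref{main} leaves two situations open, and both depend on the geometry of $\omega$. The first is when the only points of infinite area outside $\omega$ lie on $\partial\omega$. The second is the finiteness of $T^*(\omega)$ in the presence of critical points, which we do not know even for $\gamma=n=2$ in Corollary~\ref{cor:brackets}.

Our negative results use analyticity, and we do not know to what extent they persist for smooth coefficients. It would also be desirable to extend the positive result to nonsmooth coefficients which vanish on curves, such as $|x|^{2\gamma}$ with $\gamma<1$, and to operators with a drift.

In higher dimension the criterion must change. Indeed, $\partial_t-\partial_w^2-\partial_x^2-(\sin x)^{2\gamma}\partial_y^2$ on the three-torus is null controllable in any time from a slab $\{w_1<w<w_2\}$, for every $\gamma\in\mathbb N^*$, by separation of variables. Finding the right invariant in that setting is an open problem.

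\end{document}
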